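\documentclass[10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Pr{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\T{\mathcal{T}}
\def\G{\mathcal{G}}
\def\dist{\operatorname{dist}}
\def\e{\varepsilon}
\def\La{\Lambda}

\title[Coarsening of volume preserving mean curvature flows]{The coarsening law for volume preserving mean curvature flows\\ with random initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the volume preserving mean curvature flow, started from a Poisson distribution of balls with a fixed small volume fraction, coarsens at the rate $t^{1/2}$. The bounds on the length scale are two-sided and hold at every time $t\ge1$, in every dimension, through all collisions and singularities. They are uniform in the time step of the implicit Euler scheme and pass to flat flows.
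\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
This paper concerns the rate at which the volume preserving mean curvature flow coarsens. The flow moves the boundary of a set $E(t)\subset\R^N$ with normal velocity
\begin{equation}\label{flow}
V=\lambda(t)-H_{\partial E(t)},
\end{equation}
where $\lambda(t)$ is determined by the conservation of volume. It models Ostwald ripening limited by interface kinetics: small droplets vanish, large ones grow, and droplets that meet coalesce. Using a mean field model of balls that never meet, Wagner \cite{W} predicted that the typical length grows like $t^{1/2}$. Simulations with random initial data confirm the exponent for the full evolution, and show that coalescence affects the distribution of sizes \cite{CMPS}.

Since topological changes are part of the phenomenon, weak solutions are needed. We use the minimizing movement scheme of \cite{ATW,LS}, adapted to \eqref{flow} in \cite{MSS}, and its limits, the flat flows. For a bounded initial set coarsening comes to an end. Morini, Ponsiglione and Spadaro \cite{MPS} proved that the discrete flow converges to a finite union of equal balls; for flat flows in dimensions two and three see \cite{JN,JMPS,JMOS,AJJ}. They also pointed out that such unions are unstable, and conjectured that generically only one ball survives. For an infinitely extended system with generic data, the corresponding questions are whether the process can stall near equal balls, and whether it follows Wagner's law.

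The method of Kohn and Otto \cite{KO} shows, for many gradient flows, that coarsening is not faster than predicted in a time averaged sense. For \eqref{flow} such bounds are due to Dai \cite{Dai}, for disjoint convex curves, and to Mugnai and Seis \cite{MuSe}, under an assumption on collisions. The opposite bound cannot hold for all data, because a lattice of equal balls does not move. Two-sided bounds are known for the mean field equation of Lifshitz, Slyozov and Wagner, under conditions on the initial sizes \cite{Con}. We are not aware of an earlier proof of either bound for \eqref{flow} at all times when droplets collide freely.

Here we prove both. The initial set is a union of balls with Poisson centres and independent radii in $[1,2]$, occupying a small volume fraction $\theta$ of $\R^N$, $N\geq2$. The multiplier keeps the volume fraction equal to $\theta$, and $\theta$ is fixed: no dilute limit is taken. Our main result, Theorem \ref{main}, gives a constant $K=\theta^{-C(N)}$ such that, \emph{for every} $t\geq1$:
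\begin{itemize}
\item most balls of radius $\sqrt t/K$ do not meet $E(t)$;
\item most balls of radius much larger than $K\sqrt t$ contain a ball of radius $\sqrt t$ lying in $E(t)$;
\item the correlation length of $E(t)$ lies between $\sqrt t/K$ and $K\sqrt t$;
\item the perimeter per unit volume is at least $1/(K\sqrt t)$.
\end{itemize}
There are no logarithmic losses in $t$ and no time averages. The constants depend neither on the time step nor on the law of the radii, which may be arbitrarily close to a Dirac mass. In the mean field model no such uniformity is possible, since equal balls are stationary.

\subsection{Collisions and correlation inequalities}
In infinite volume the multiplier is deterministic. This restores the comparison principle, so that $E(t)$ is an increasing function of the Poisson process and two correlation inequalities become available.

The Harris--FKG inequality prevents stalling. If droplets of some size are present, then with a probability bounded below several of them overlap and form a larger one. If the critical size stayed behind for too long, these rare droplets would grow until they violate the volume constraint. This gives a rigorous role to the encounters of Lifshitz and Slyozov \cite{LiSl}.

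The van den Berg--Kesten inequality prevents avalanches of coalescence, provided that clusters of each diameter $R$ are rare. The difficulty is that the constraint controls volumes and not diameters, while we know nothing about the shapes produced by singularities, or about the regularity of $\lambda$. We show that a typical cluster of diameter $R$ must contain a ball of radius comparable to $R$ at one of three deterministic times. The volume constraint then bounds its probability by $C\theta$. This estimate is restored at every scale with the same constant, which is why no logarithms appear.

Several ingredients have precedents. Extracting a subcluster of prescribed size goes back to Aizenman and Lebowitz \cite{AL}, and our count of paths is that of greedy lattice animals \cite{CGGK}. Related multiscale arguments appear in \cite{FSS,Gou}. The use of Alexandrov reflection to make a growing droplet round comes from \cite{CG,FK}; for flat flows with separated components it was developed by Kwon and Liu \cite{KL}.

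\subsection{Comments and open questions}
The length scales are bounded from both sides, but the perimeter is bounded only from below. We do not prove the matching upper bound $Ct^{-1/2}$ on the perimeter, which would require excluding large amounts of fine structure inside rare clusters. Large volume fractions and convergence to a self-similar law are also left open, and the dependence of $K$ on $\theta$ is not optimized. Finally, the theorem shows that stalling does not occur in infinite volume. It does not settle the conjecture of \cite{MPS} for bounded sets.

\subsection{Structure of the paper}
Section \ref{s:inc} treats one step of the scheme. Section \ref{s:forc} introduces barriers and clusters for a prescribed multiplier. Section \ref{s:multi} contains the multiscale estimate. In Section \ref{s:flow} we construct the volume preserving flow and prove the coarsening law.

\section{The incremental problem}\label{s:inc}

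Throughout the paper $h\in(0,1]$ is the time step and
\[
n:=N-1,\qquad \beta:=N+1,\qquad b:=4\beta,\qquad A:=8\beta .
\]
Balls are open, and $B_\rho(x)=\emptyset$ if $\rho\le0$. For a bounded open set $E\ne\emptyset$ let $d_E:=\dist(\cdot,E)-\dist(\cdot,\R^N\setminus E)$. Given $\sigma\in\R$, consider
\begin{equation}\label{inc}
\min_F\Big\{P(F)+\frac1h\int_F(d_E-\sigma)\,dx\Big\}.
\end{equation}
This is the problem of \cite{MPS}, with the volume constraint replaced by the multiplier $\lambda=\sigma/h$.

We recall some standard facts \cite{ATW,Ch,Mag}. If $g$ is continuous and tends to $+\infty$ at infinity, the functional $J_g(F):=P(F)+h^{-1}\int_Fg$ has a smallest and a largest minimizer, both bounded. We identify a minimizer with its set of points of density one, which is open. If $g_1\ge g_2$, the smallest minimizer of $J_{g_1}$ is contained in that of $J_{g_2}$. If $g_1>g_2$, every minimizer of $J_{g_1}$ is contained in every minimizer of $J_{g_2}$.

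Let $T_\sigma E$ be the smallest solution of \eqref{inc}, and $T_\sigma\emptyset:=\emptyset$. The map $T_\sigma$ is increasing and commutes with isometries. Comparison with translates gives
\begin{equation}\label{gap}
T_\sigma E+B_{s}\subset T_{\sigma+s}E,\qquad\qquad E+B_s\subset F\ \Longrightarrow\ T_\sigma E+B_s\subset T_\sigma F .
\end{equation}

\begin{lemma}\label{onestep}
The following properties hold.
\begin{itemize}
\item[i)] If $T_\sigma B_\rho\neq\emptyset$, then $T_\sigma B_\rho=B_r$ with $r+nh/r=\rho+\sigma$.
\item[ii)] Let $a\ge\beta\sqrt h$. The ball $B_{a-2nh/a}(x)$ is contained in $T_\sigma E$ if $d_E(x)\le\sigma-a$. It is disjoint from every solution of \eqref{inc} if $d_E(x)\ge\sigma+a$.
\item[iii)] Let $|\sigma|\le\beta$. Then $T_\sigma E\subset E+B_{2\beta}$. If $\dist(E,E')>b$, then $T_\sigma(E\cup E')=T_\sigma E\cup T_\sigma E'$.
\item[iv)] Let $H$ be an open half-space and let $x\mapsto x^*$ be the reflection in $\partial H$. If $(E\cap H)^*\subset E$, then $(T_\sigma E\cap H)^*\subset T_\sigma E$.
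\end{itemize}
\end{lemma}

\begin{proof}
Let $g_a(y):=|y|-a$. By symmetrization, a nonempty minimizer of $J_{g_a}$ is a ball $B_r$. Differentiating twice in $r$, we see that $r$ is the larger root of $r+nh/r=a$. This proves i), and gives $r\ge a/2$ and $r\ge a-2nh/a$. If $a\ge\beta\sqrt h$, then $J_{g_a}(B_a)<0$, so $B_r$ is the only minimizer.

For ii) take $x=0$ and set $g:=d_E-\sigma$, which is $1$-Lipschitz. In the first case $g\le g_a$ and we use comparison. In the second case $g+g_a\geq0$. Since $P(F\setminus B_r)+P(B_r\setminus F)\le P(F)+P(B_r)$, for a minimizer $F$ of $J_g$ we get
\[
J_g(F\setminus B_r)+J_{g_a}(B_r\setminus F)\le J_g(F)+J_{g_a}(B_r).
\]
Thus $B_r\setminus F$ minimizes $J_{g_a}$, and $F\cap B_r=\emptyset$.

By ii), if $|\sigma|\le\beta$ all solutions lie in $\{d_E<2\beta\}$. If $\dist(E,E')>b$, the sets $\{d_E<2\beta\}$ and $\{d_{E'}<2\beta\}$ are at positive distance, and $d_{E\cup E'}$ equals $d_E$ on the first and $d_{E'}$ on the second. So the problem splits, proving iii).

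In iv) we have $d_E(x^*)\le d_E(x)$ for $x\in H$. Polarization away from $H$ preserves volume and does not increase perimeter \cite{BS}, so it maps $T_\sigma E$ to a minimizer of the same volume. Since $T_\sigma E$ is the smallest minimizer, it equals its polarization.
\end{proof}

\section{Discrete flows with a prescribed multiplier}\label{s:forc}

In this section and the next we fix numbers $\sigma_1,\sigma_2,\ldots\in[-\beta,\beta]$. We call the indices \emph{times}. An \emph{evolution} is a sequence of bounded open sets with $F_j=T_{\sigma_j}F_{j-1}$.

\subsection{Two length scales}
Set $t_j:=jh$ and $\La_j:=\sigma_1+\dots+\sigma_j$. Let $\ell_k$ be the smallest $\ell\ge1$ such that
\begin{equation}\label{ell}
\La_j-\La_i+\ell\ \ge\ \frac{t_j-t_i}{\ell}\qquad\text{for all }0\le i\le j\le k,
\end{equation}
and let $L_k:=\ell_k+\max_{j\le k}\La_j$. Roughly, $\ell_k$ is the largest radius of a ball that could have disappeared by time $k$, and $L_k$ bounds how much a ball could have grown. Both sequences are nondecreasing and start from $1$. Since $\ell_{k+1}\le\ell_k+\beta+1$, and by \eqref{ell}, we have for $i\leq k$
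\begin{equation}\label{basic}
L_{k+1}\le C(N)L_k,\qquad t_k\le\ell_kL_k,\qquad \La_k\ge L_k-2\ell_k,\qquad \La_k-\La_i\le L_k .
\end{equation}
A time $k$ is \emph{balanced} if $L_k\le2A\ell_k$. The time $0$ is balanced. We write $\bar k$ for the last balanced time not exceeding $k$.

\begin{lemma}\label{barriers}
Let $(F_j)$ be an evolution and let $i\le j$.
\begin{itemize}
\item[i)] If $F_i\subset B_\rho(x)$, then $F_j\subset B_{\rho+\La_j-\La_i}(x)$.
\item[ii)] Let $B_\rho(x)\subset F_i$ and $w\ge\beta$. If $\rho_s:=\rho+\La_s-\La_i-2n(t_s-t_i)/w\ge w$ for $i<s\le j$, then $B_{\rho_j}(x)\subset F_j$. In particular, if $\rho\ge A\ell_j$, then $F_j$ contains the ball with centre $x$ and radius
\begin{equation}\label{growth}
\frac\rho2+\Big(1-\frac{4n\ell_j}{\rho}\Big)(\La_j-\La_i+\ell_j)\ \ge\ \frac\rho2+\frac12(\La_j-\La_i+\ell_j)\ \geq\ \frac\rho2 .
\end{equation}
\item[iii)] If $\ell_k>1$, there are times $i^*<j^*\le k$ for which \eqref{ell} with $\ell=\ell_k$ is an equality. If $F_{i^*}$ lies in a ball of radius $\ell_k$, then $F_{j^*}=\emptyset$.
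\item[iv)] If $F_i\subset B_a(x)$ and $y\in F_j$, then $B_{|y-x|-2a}(x)\subset F_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Item i) follows from Lemma \ref{onestep}-i), and the first part of ii) follows from Lemma \ref{onestep}-ii), by induction. For \eqref{growth} take $w=\rho/2$ and bound $t_s-t_i$ by \eqref{ell}.

In iii) the two times exist by the minimality of $\ell:=\ell_k$. For $i^*\le s\le j^*$ set $\gamma_s:=\ell+\La_s-\La_{i^*}-(t_s-t_{i^*})/\ell$. Then $\gamma_{i^*}=\ell$ and $\gamma_{j^*}=0$, and \eqref{ell} for the pair $s,j^*$ gives $\gamma_s\le\ell$. Let $r_s$ be the radius of a ball evolving from $r_{i^*}=\ell$. If $r_{s-1}\le\gamma_{s-1}$ and the ball survives, then $r_s+nh/r_s\le\gamma_s+h/\ell\le\ell+h/\ell$. This forces $r_s\le\ell$, and in turn $r_s\le\gamma_s$. So the ball is empty at time $j^*$.

For iv) take $x=0$ and $|z|<|y|-2a$. The hyperplane bisecting $y$ and $z$ has distance $(|y|^2-|z|^2)/(2|y-z|)>a$ from the origin. Hence the half-space containing $y$ misses $F_i$, and Lemma \ref{onestep}-iv) gives $z\in F_j$.
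\end{proof}

\subsection{Clusters}
A \emph{particle} is a pair $(x,r)\in\R^N\times[1,2]$. For a finite set $S$ of particles, let $E^S_j$ be the evolution starting from $E_0^S:=\bigcup_{(x,r)\in S}B_r(x)$. It is increasing in $S$. The \emph{track} of $(S,j)$ is $\T(S,j):=\bigcup_{i\le j}E^S_i$, and $D(S,j)$ is its diameter.

Two sets $S',S''$ \emph{touch} at time $i$ if $E^{S'}_i$ and $E^{S''}_i$ are nonempty and at distance at most $b$. A nonempty set $S$ is \emph{$j$-connected} if, for every partition of $S$ into two nonempty parts, the parts touch at some time $i\le j$. By monotonicity, the union of two $j$-connected sets is $j$-connected if they intersect, or if they touch at a time $i\le j$. Hence the maximal $j$-connected subsets of $S$, its \emph{$j$-clusters}, form a partition of $S$ and do not touch up to time $j$. By Lemma \ref{onestep}-iii), the evolution of a union of $j$-clusters is the union of their evolutions up to time $j+1$.

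A \emph{state} is a pair $V=(S,j)$ such that $S$ is $j$-connected and $E^S_j\ne\emptyset$. We call $j$ its time and $E^S_j$ its \emph{set}. States are \emph{disjoint} if they have no particle in common. Every state has $D\ge2$, and by Lemma \ref{barriers}-iii)
\begin{equation}\label{alive}
D(S,j)\ge\ell_j .
\end{equation}
A \emph{line} is a finite sequence of states, starting with a single particle at time $0$, in which each move is of one of two kinds:
\begin{itemize}
\item a \emph{time step} $(S,i)\to(S,i+1)$;
\item an \emph{absorption} $(S,i)\to(S\cup S',i)$ of a state $(S',i)$ disjoint from $(S,i)$, where $S$ and $S'$ touch at time $i$ and not before, and $D(S',i)\le D(S,i)$.
\end{itemize}
In an absorption, the new set and the new track are the unions of the two old ones. For $R\ge1$, an \emph{$R$-witness} is a state with $R\le D\le 2R+b$.

\begin{lemma}\label{lines}
Every state $V$ is the end of a line. If $1\le R\le D(V)$, the first state $V(R)$ of the line with $D\ge R$ is an $R$-witness.
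\end{lemma}

\begin{proof}
We build the line backwards from $(S,j)$. If $j\geq1$ and $S$ is $(j-1)$-connected, we pass to $(S,j-1)$. Otherwise, unless we have finished, $S$ has at least two $(j-1)$-clusters; for $j=0$ we use the single particles. Join two of them if they touch at time $j$. The resulting graph is connected, because $S$ is $j$-connected. Split it into two connected subgraphs, and pass to the union with the larger $D$.

The first state has $D\le4\leq b$, and each move increases $D$ to at most $2D+b$. This proves the second claim.
\end{proof}

\section{A multiscale estimate}\label{s:multi}

Let $\mu$ be a probability measure on $[1,2]$, and let $\Pi$ be a Poisson process of particles with intensity $z\,dx\otimes\mu$. Define the stationary random open sets
\begin{equation}\label{Ek}
E_j:=\bigcup\{E^S_j:\ S\subset\Pi\text{ finite}\}.
\end{equation}
We choose $z$ so that $\Pr(0\in E_0)=\theta\leq\frac12$; then $z\le C(N)\theta$. From now on all states consist of particles of $\Pi$.

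An event is \emph{increasing} if it is preserved when particles are added. We use two inequalities for increasing events $G_1,\dots,G_a$.
\begin{itemize}
\item The Harris--FKG inequality \cite[Theorem 20.4]{LP}: $\Pr(\bigcap_s G_s)\ge\prod_s\Pr(G_s)$.
\item The BK inequality \cite{vdB}: if the events depend on a bounded region, the probability that they are realized by pairwise disjoint subsets of $\Pi$ is at most $\prod_s\Pr(G_s)$.
\end{itemize}
The quantity to be estimated is
\[
g(R,k):=\Pr\big(\text{some $R$-witness of time at most $k$ has a track meeting }B_R\big).
\]
This event is increasing and depends only on the particles centred in $B_{3R+b}$.

We fix a parameter $\kappa\ge1$, which will later be chosen in terms of $N$. The letters $C,c$ denote positive constants depending only on $N$ and $\kappa$, and $\theta$ is always smaller than such a constant. We set
\[
M:=\theta^{-1/(8N)},\qquad \eta:=M^{-1/3},\qquad c_1:=\frac1{128A},\qquad C_0:=1+3\Big(\frac{4+b}{c_1}\Big)^N .
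\]
It is important that $c_1$ does not depend on $\kappa$.

\begin{definition}\label{round}
Fix $R\geq1$ and $k$. Let $k_1$ be the last time $i\le k$ with $\ell_i<R/M$, or $k_1:=0$ if $R\le M$. Let $(S,j)$ be an $R$-witness with $j\le k$, and put $j_1:=\min\{j,k_1\}$. We say that $(S,j)$ is \emph{round} if there are $x\in\T(S,j_1)$ and a real number $\rho\le2+\eta R$ such that, with $\rho_i:=\rho+\La_i$,
\[
\T(S,j_1)\subset B_{\rho_{j_1}+\eta R}(x)\qquad\text{and}\qquad B_{\rho_i-\eta R}(x)\subset E^S_i\quad\text{for all }i\le j_1 .
\]
\end{definition}
By Lemma \ref{barriers}-i), a round witness also satisfies
\begin{equation}\label{outer}
E^S_i\subset B_{\rho_i+\eta R}(x)\qquad\text{for all }i\ge j_1 .
\end{equation}

\begin{lemma}\label{three}
Given $R$ and $k$, there are three deterministic times, at most $k$, with the following property. For every round $R$-witness $(S,j)$, at one of these times $i$ the set $E^S_i$ contains $B_{c_1R}(x)$, with $x$ as in Definition \ref{round}.
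\end{lemma}

\begin{proof}
Put $c_2:=4c_1=1/(32A)$. If $\rho_{j_1}\ge c_2R$, then $B_{c_2R/2}(x)\subset E^S_{j_1}$. By \eqref{growth}, or trivially if $k_1=0$, we get $B_{c_1R}(x)\subset E^S_{k_1}$.

Otherwise $\T(S,j_1)\subset B_{2c_2R}(x)$, which implies $R\ge16A$. Let $k_2$ be the last time $i\le k$ with $\ell_i\le R/(4A)$.

Suppose that $j\le k_2$. Since $D(S,j)\ge R$, at some time in $(j_1,j]$ the evolution has a point at distance at least $R/3$ from $x$. At that time it contains $B_{R/4}(x)$, by Lemma \ref{barriers}-iv). Then \eqref{growth} gives $B_{R/8}(x)\subset E^S_{k_2}$.

Suppose that $j>k_2$. Then $\ell_{k_2+1}>R/(4A)$ and $E^S_{k_2+1}\neq\emptyset$. Let $k_3$ be the time $i^*$ of Lemma \ref{barriers}-iii), applied at time $k_2+1$. The set $E^S_{k_3}$ has a point at distance at least $R/(4A)$ from $x$. Hence $k_3>j_1$, and Lemma \ref{barriers}-iv) gives $B_{R/(8A)}(x)\subset E^S_{k_3}$.
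\end{proof}

The next proposition is the core of the paper.

\begin{proposition}\label{multi}
Let $q:=16N(N(\kappa+3)+2)$. There is $Y_0=Y_0(N,\kappa)\geq1$ such that the following holds for small $\theta$. Assume that
\begin{equation}\label{H}
\Pr(0\in E_j)\le\theta\qquad\text{and}\qquad L_j\le\theta^{-\kappa}L_{\bar\jmath}\qquad\text{for all }j\le k .
\end{equation}
\begin{itemize}
\item[i)] If $1\le R\le Y_0L_k$, then $g(R,k)\le C_0\theta$. Moreover, with probability at least $1-\theta^{3/2}$, all $R$-witnesses of time at most $k$ whose track meets $B_R$ are round.
\item[ii)] If $R>Y_0L_k$, then $g(R,k)\le C_0\theta^2(Y_0L_k/R)^q$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $m$ be the least integer with $m\ge 8+4(N+q+1)(\kappa+4)$, and let $Y:=100^m$. The constant $Y_0\ge Yb$ is chosen in Step 4. We argue by induction, assuming the result at all scales $r\le R/2$ and all times up to $k$. In particular, for these scales,
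\[
g(r,k)\le\bar g(r):=C_0\theta\min\{1,(Y_0L_k/r)^q\}.
\]
All witnesses below have time at most $k$.

\smallskip\noindent{\bf Step 1.} (Reductions) In i), the bound on $g$ follows from the statement about roundness. Indeed, by Lemma \ref{three}, a round witness whose track meets $B_R$ forces $|E_i\cap B_{(4+b)R}|\ge|B_{c_1R}|$ at one of three fixed times. By \eqref{H} and Markov's inequality, this has probability at most $(C_0-1)\theta$.

If $R\le M$, then outside an event of probability $(C\theta M^N)^2\leq C\theta^{7/4}$ at most one particle is centred in $B_{3R+b}$. A witness made of one particle is round, with $\rho$ its radius. This proves i) for $R\le M$, and starts the induction because $Y_0\le M$.

We may thus assume that $R>M$ or $R>Y_0L_k$. In both cases $R\ge Y_0$, and the tracks of interest lie in $U:=B_{4R}$.

\smallskip\noindent{\bf Step 2.} (A good event) Put $\hat R:=\min\{R,L_k\}$. If $\theta^2\hat R<1$, set $r_0:=1$ and $R_0:=b$. Otherwise let $j$ be the last time with $L_j\le\theta^2\hat R$, and let $k_0:=\bar\jmath$. By \eqref{basic} and \eqref{H},
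\[
c\,\theta^{\kappa+2}\hat R\le L_{k_0}\le\theta^2\hat R .
\]
In this case let $r_0$ be the power of $2$ in $(\ell_{k_0}/2,\ell_{k_0}]$, and set $R_0:=\sqrt M L_{k_0}R/\hat R\le\theta R$. In both cases
\begin{equation}\label{r0}
Y_0\theta^{\kappa+3}\hat R\le r_0\le R_0,\qquad b\le R_0\le R/Y,
\end{equation}
and, since $k_0$ is balanced,
\begin{equation}\label{r0bis}
R\le Y_0L_k\quad\Longrightarrow\quad r_0\ge\theta^{\kappa+3}R\ \text{ and }\ Y^2R_0<Mr_0 .
\end{equation}
For $r\le R/2$ define
\[
\e_r:=\bar g(r)^{1/(2N)}\le CM^{-4},\qquad m_r:=8+4(N+q+1)\frac{\log(R/r)}{\log(1/\theta)} .
\]
Note that $m_r\le m$ if $r\ge\theta^{\kappa+4}R$. By \eqref{r0}, at most $C\log(1/\theta)$ dyadic $r\in[r_0,R/2]$ are below $Y_0L_k$, and beyond that scale $\e_r$ decays geometrically. Therefore
\begin{equation}\label{sumeps}
\sum_{r\in[r_0,R/2]\text{ dyadic}}\e_r\le M^{-3}.
\end{equation}
Let $\G$ be the event on which the following two conditions hold.
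\begin{itemize}
\item[(G1)] If $r\in[r_0,R/2]$ is dyadic, $a\ge m_r$, and $z_1,\dots,z_a\in U$ lie in the tracks of $a$ pairwise disjoint $r$-witnesses, then $\sum_{s<a}|z_{s+1}-z_s|>ar/\e_r$.
\item[(G2)] If $k_0$ is defined, no $R_0$-witness of time at most $k_0$ has a track meeting $U$.
\end{itemize}
We claim that
\begin{equation}\label{PG}
\Pr(\G^c)\le\theta\,\bar g(R).
\end{equation}

Suppose that (G1) fails for given $r$ and $a$. Replace each $z_s$ by a point of $(r/\sqrt N)\Z^N$ at distance less than $r$. This gives a lattice sequence of length at most $3ar/\e_r$. There are at most $C(R/r)^N(C\e_r^{-N})^a$ such sequences, as one sees from $\sum_{v\in\Z^N}e^{-\e_r|v|}\le C\e_r^{-N}$. By the BK inequality, each has probability at most $\bar g(r)^a$. Since $a\ge8$, the probability of failure is at most
\[
C(R/r)^N\big(C\bar g(r)^{1/2}\big)^a\le C(R/r)^N\bar g(r)\,\theta^{a/4}.
\]
Now $\bar g(r)\le(R/r)^q\bar g(R)$ and $\theta^{m_r/4}=\theta^2(r/R)^{N+q+1}$. Summing over $a\ge m_r$ and over $r$ gives $C\theta^2\bar g(R)$.

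By the induction hypothesis at time $k_0$, condition (G2) fails with probability at most
\[
C\Big(\frac R{R_0}\Big)^NC_0\theta\Big(\frac{Y_0L_{k_0}}{R_0}\Big)^q\le C\theta^{-N(\kappa+3)}Y_0^qM^{-q/2}\,\bar g(R)=CY_0^q\theta^2\bar g(R).
\]
This proves \eqref{PG}.

In Steps 3--6 we work on $\G$. We fix an $R$-witness whose track meets $B_R$, and a line ending at it. By (G2) and Lemma \ref{lines},
\begin{equation}\label{late}
\text{every state of the line with $D\ge R_0$ has a time $i$ with $\ell_i\ge r_0$.}
\end{equation}
The constants in Steps 3 and 4 do not depend on $Y_0$.

\smallskip\noindent{\bf Step 3.} (Speed of the line) Let $V$ precede $V'$ on the line, with times $i$ and $j$, and let $D(V)\ge R_0$. Assume that all states absorbed between them have $D\le d$, where $\theta^{\kappa+4}R\le d\le R/2$. We claim that, for $\beta\le u\le M$, every point of $\T(V')$ is within distance
\begin{equation}\label{speed}
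\Big(1+\frac Cu\Big)(\La_j-\La_i+2\ell_j)+Cu(\ell_j+d)
\end{equation}
of $\T(V)$.

Take $y$ in the set of $V'$. Put $w:=u\ell_j$ and, for $s\le j$,
\[
\gamma_s:=\La_j-\La_s+\ell_j+w+\frac{2n(t_j-t_s)}w .
\]
By \eqref{ell},
\[
w\le\gamma_s\le\Big(1+\frac{2n}u\Big)(\La_j-\La_s+\ell_j)+u\ell_j .
\]
By Lemma \ref{onestep}-ii), if $B_{\gamma_s}(y)$ meets $T_{\sigma_s}F$, then $B_{\gamma_{s-1}}(y)$ meets $F$. So, going backwards along the line, the ball $B_{\gamma_s}(y)$ keeps meeting the set of the current state, $s$ being the current time. This goes on until we reach $V$, or until the ball meets the set of an absorbed state $W_1$ at some point $z_1$. In the latter case we jump from $z_1$ to a point $y_1$ in the set of the absorbing state, with $|z_1-y_1|\le D(W_1)+b+1$, and restart the construction from $y_1$ at that time $s$. Note that $\ell_s\le D(W_1)$ by \eqref{alive}.

We obtain a polygonal path $y,z_1,y_1,\dots,z_Q,y_Q,y_{Q+1}$ ending in the set of $V$. The states $W_1,\dots,W_Q$ are pairwise disjoint. The increments of $\La$ telescope, so the length $X$ of the path satisfies
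\begin{equation}\label{X}
X\le\Big(1+\frac{2n}u\Big)(\La_j-\La_i+\ell_j)+Cu\Big(\ell_j+\sum_{p=1}^QD(W_p)\Big).
\end{equation}
By \eqref{alive} and \eqref{late}, $r_0\le D(W_p)\le d$. For dyadic $r$, let $a_r$ be the number of $p$ with $r\le D(W_p)<2r$. These states are $r$-witnesses, so (G1) gives $a_r<m_r$ or $a_rr\le\e_rX$. By \eqref{sumeps},
\[
\sum_pD(W_p)\le2M^{-3}X+2\sum_{r\le d}rm_r\le2M^{-3}X+Cd .
\]
Inserting this in \eqref{X} and using $u\le M$, we get
\[
X\le\Big(1+\frac Cu\Big)(\La_j-\La_i+\ell_j)+Cu(\ell_j+d).
\]
The same bound applies to each intermediate state. If its time is $s$, then $\La_s-\La_i+\ell_s\le\La_j-\La_i+2\ell_j$ by \eqref{ell}. Finally, the track of an absorbed state is within distance $d+b+1$ of the set of the absorbing one. The claim follows.

\smallskip\noindent{\bf Step 4.} (Quiet stretches and proof of ii)) Let $\max\{YR_0,\theta^{\kappa+3}R\}\le r\le R$. We claim that there is $r'\in[r/Y,r/100]$ such that
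\begin{equation}\label{quiet}
\text{all states absorbed between $V(r')$ and $V(100r')$ have $D<r/M$.}
\end{equation}
Otherwise each of the $m$ stretches given by $r'=100^{-s}r$, $1\le s\le m$, absorbs a state with $D\ge r/M$. These states are disjoint and have $D\ge r_0$. Let $r''$ be the larger of $r_0$ and the greatest power of $2$ not exceeding $r/M$. By Lemma \ref{lines} we find $m\ge m_{r''}$ disjoint $r''$-witnesses with tracks in $\T(V(r))$. This set has diameter at most $3r\le6Mr''$, which contradicts (G1).

Apply \eqref{quiet} with $r=R$, and \eqref{speed} with $u=\beta$ and $d=R/M$. Since $D(V(r'))\le3r'$, \eqref{basic} gives $97r'\le CL_k+CR/M$. Hence $R\le CYL_k$. We choose $Y_0$ larger than this constant $CY$ and than $Yb$. If $R>Y_0L_k$, there is then no witness on $\G$, and ii) follows from \eqref{PG}.

From now on $M<R\le Y_0L_k$.

\smallskip\noindent{\bf Step 5.} (The line contains a ball) We claim that there is $\delta=\delta(N,\kappa)>0$ with the following property. If $YR_0\le r\le R$, the evolution of the particles of $V(r)$ contains a ball of radius $\delta r$ at some time not later than that of $V(r)$.

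We use induction on $r$. By \eqref{r0} and \eqref{r0bis}, Step 4 applies. Take $r'$ as in \eqref{quiet}, and let $i$ and $j$ be the times of $V(r')$ and $V(10r')$.

If $\ell_j\ge r/M$, then by \eqref{alive} and \eqref{quiet} nothing is absorbed between $V(10r')$ and $V(100r')$. The track of $V(10r')$ lies in a ball $B_{22r'}(x)$, and later on this stretch the evolution reaches distance $49r'$ from $x$. By Lemma \ref{barriers}-iv) it then contains a ball of radius $5r'\ge5r/Y$.

If $\ell_j<r/M$, then \eqref{late} and \eqref{r0bis} give $r>Mr_0>Y^2R_0$. So $r'>YR_0$, and by induction there is a ball of radius $\delta r'\ge A\ell_j$ at a time $i_0\le i$. The diameter increases by at least $7r'$ between $V(r')$ and $V(10r')$. Hence \eqref{speed}, with $u=\beta$ and $d=r/M$, gives $\La_j-\La_i\ge cr'$, where $c$ does not depend on $\delta$. By \eqref{growth}, at time $j$ there is a ball of radius
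\[
\tfrac12(\La_j-\La_{i_0}+\ell_j)\ge\tfrac12(\La_j-\La_i)\ge\frac{cr}{2Y}.
\]
The claim follows with $\delta:=\min\{5,c/2\}/Y$.

\smallskip\noindent{\bf Step 6.} (Roundness) By the BK inequality and the induction hypothesis, outside an event of probability $(CM^N\theta)^2\leq C\theta^{7/4}$ there are no two disjoint $(R/M)$-witnesses with tracks meeting $U$. Assume this in addition to $\G$. The total exceptional probability is less than $\theta^{3/2}$.

Let $(S,j)$ be the final state of the line. An absorbed state has $D$ at most that of the absorbing one, so by Lemma \ref{lines} all absorbed states have $D<R/M$. By \eqref{alive} there is no absorption after time $k_1$. Thus $(S,j_1)$ is on the line, and $\ell_{j_1}<R/M$.

Put $R':=R/\sqrt M$, so that $R'\ge YR_0$. If $D(S,j_1)<R'$, take any $x\in\T(S,j_1)$ and $\rho:=-\La_{j_1}$. By \eqref{ell}, $\rho_i\le\ell_{j_1}<\eta R$ for $i\le j_1$, and the witness is round.

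Otherwise let $i_1\le j_1$ be the time of $V(R')$, and put $\rho:=-\La_{i_1}$. As before, $\rho_i<\eta R$ for $i\le i_1$, and in particular $\rho<\eta R$. Step 5 gives a ball $B_{\delta R'}(x)\subset E^S_{i_0}$ with $i_0\le i_1$ and $x\in\T(V(R'))$. For $i_1\le i\le j_1$, by \eqref{growth} the set $E^S_i$ contains the ball with centre $x$ and radius
\[
\Big(1-\frac C{\sqrt M}\Big)(\La_i-\La_{i_0}+\ell_i)\ge\Big(1-\frac C{\sqrt M}\Big)\max\{\rho_i,0\}.
\]
Since $D(S,j)\le3R$, we deduce that $\rho_i\le CR$, and then that $B_{\rho_i-\eta R}(x)\subset E^S_i$. On the other hand, \eqref{speed} with $u=\sqrt M$ and $d=R/M$ shows that $\T(S,j_1)$ lies within distance $\rho_{j_1}+CR/\sqrt M$ of $x$. So the witness is round, and the proof is complete.
\end{proof}

We record some consequences of \eqref{H}. Declare two particles of $\Pi$ equivalent if they lie in a finite $k$-connected set, and call the classes the $k$-clusters of $\Pi$. \emph{Almost surely they are all finite.} Indeed, an infinite class contains $k$-connected sets of arbitrarily large diameter through a given particle. Each of them is a state at the last time $j\le k$ at which its evolution is nonempty, and has the same track. This gives $R$-witnesses with tracks meeting $B_R$ for infinitely many dyadic $R$, an event of probability zero by Proposition \ref{multi}-ii).

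Thus, for $j\le k+1$, the set $E_j$ is the disjoint union of the sets $E^S_j$ over all $k$-clusters $S$. This family is locally finite, by Lemma \ref{onestep}-iii). If $E_k^S$ meets $B_{\ell_k/2}$, then by \eqref{alive} the state $(S,k)$ is an $R$-witness for some dyadic $R>\ell_k/2$. Summing over dyadic scales, we obtain
\begin{align}
\Pr\big(E_k\cap B_{\ell_k/2}\ne\emptyset\big)&\le C\theta\big(1+\log(L_k/\ell_k)\big),\label{void}\\
\Pr\big(0\in E^S_k\text{ for a $k$-cluster $S$ with }D(S,k)\ge R\big)&\le C\theta(L_k/R)^q\qquad\text{for }R\ge L_k.\label{tail}
\end{align}
If $k$ is balanced, only boundedly many scales lie in $(\ell_k/2,Y_0L_k]$. Using also the BK inequality, we find that outside an event of probability $C\theta^{3/2}$
\begin{equation}\label{typ}
\begin{gathered}
\text{at most one $k$-cluster $S$ has $E^S_k\cap B_{\ell_k/2}\ne\emptyset$, and for it $(S,k)$ is}\\
\text{a round $R$-witness, with $R$ dyadic and $\ell_k/2<R\le Y_0L_k$.}
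\end{gathered}
\end{equation}

\section{The volume preserving flow}\label{s:flow}

\subsection{Construction of the flow}
From now on $\mu$ has a density. We look for numbers $\sigma_k$ such that the sets \eqref{Ek} satisfy $\Pr(0\in E_k)=\theta$ for all $k$. To use Proposition \ref{multi} we must propagate the second condition in \eqref{H}. This is where the Harris--FKG inequality enters.

Let $\nu=\nu(N)$ be the number of balls of radius $c_1/(8A)$ needed to cover $B_A$. It does not depend on $\kappa$, so we can now fix
\[
\kappa:=2\nu+1 .
\]
All constants now depend only on $N$.

\begin{lemma}\label{seeds}
Assume \eqref{H}, with $\Pr(0\in E_j)=\theta$ for $j\le k$. Then, with probability at least $\theta^{2\nu}$, the evolution of the particles centred in $B_{CL_{\bar k}}$ contains $B_{L_k/2}$ at time $k$. Moreover, $L_k\le\theta^{-2\nu}L_{\bar k}$.
\end{lemma}

\begin{proof}
Write $L:=L_{\bar k}$. Since $\Pr(0\in E_{\bar k})=\theta$, \eqref{typ} at time $\bar k$ provides, with probability at least $\theta/2$, a round $R$-witness in $B_{CL}$. Here $R>L/(4A)$ takes one of boundedly many values. By Lemma \ref{three} there is a fixed time $i\le\bar k$ at which, with probability at least $c\theta$, the particles in $B_{CL}$ produce a ball of radius $c_1L/(4A)$ centred in $B_{CL}$. Halving the radius, we may fix the centre too, and the probability is still at least $c\theta\ge\theta^2$.

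Apply the Harris--FKG inequality to $\nu$ translates of this event. With probability at least $\theta^{2\nu}$, the evolution of the particles in a larger ball $B_{CL}$ contains $B_{AL}$ at time $i$. By \eqref{growth} it then contains $B_L$ at time $\bar k$.

For $\bar k<j\le k$ we have $L_j>2A\ell_j$. Hence \eqref{basic} gives $2At_j\le L_j^2$ and $\La_j\ge(1-1/A)L_j$. In particular
\[
\sum_{s=\bar k+1}^j\frac h{L_s}\le\sum_{s=1}^j\frac h{\sqrt{2At_s}}\le\frac{2\sqrt{t_j}}{\sqrt{2A}}\le\frac{L_j}A .
\]
Since $\La_{\bar k}\le L$, it follows that
\[
r_j:=L+\La_j-\La_{\bar k}-4n\sum_{s=\bar k+1}^j\frac h{L_s}\ \ge\ \Big(1-\frac{4n+1}A\Big)L_j\ \ge\ \frac{L_j}2\ \ge\ \beta .
\]
By Lemma \ref{onestep}-ii) and induction on $j$, the evolution contains $B_{r_j}$ at time $j$. This proves the first claim.

There are at least $(cL_k/L)^N$ points of $B_{L_k/2}$ for which the translates of this event are independent. Each of these events implies $0\in E_k$. Therefore
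\[
1-\theta\le\exp\big(-\theta^{2\nu}(cL_k/L)^N\big),
\]
and $L_k/L\le C\theta^{-2\nu/N}\le\theta^{-2\nu}$.
\end{proof}

\begin{proposition}\label{constr}
For $\theta\le\theta_0(N)$ there is a unique sequence $(\sigma_k)$ such that $\Pr(0\in E_k)=\theta$ for all $k$. It satisfies $|\sigma_k|\le\beta\sqrt h$, and \eqref{H} holds for every $k$.
\end{proposition}

\begin{proof}
Suppose that $\sigma_1,\dots,\sigma_k$ have been found and that \eqref{H} holds. By Lemma \ref{seeds} and \eqref{basic}, $L_{k+1}\le\theta^{-\kappa}L_{\bar k}$ for every choice of $\sigma_{k+1}\in[-\beta,\beta]$. So it remains to adjust the volume. For $|\sigma|\le\beta\sqrt h$ let
\[
v(\sigma):=\Pr\Big(0\in\bigcup_ST_\sigma E^S_k\Big),
\]
the union being over the $k$-clusters. By Lemma \ref{onestep}-ii), $v(-\beta\sqrt h)\le\theta\le v(\beta\sqrt h)$. We show that $v$ is continuous.

Fix $\sigma$ and a finite set $S$, and add the same number $s$ to all its radii. By \eqref{gap}, the function $d_{E^S_k}$ is strictly decreasing in $s$ whenever $E^S_k\ne\emptyset$. The solutions of \eqref{inc} for different $s$ are therefore nested. Comparing their volumes, we see that they are unique for all but countably many $s$. Since $\mu$ has a density, Fubini's theorem shows that almost surely \eqref{inc} with $E=E_k^S$ has a unique solution for every finite $S\subset\Pi$. By compactness, $T_{\sigma'}E^S_k\to T_\sigma E^S_k$ in $L^1$ as $\sigma'\to\sigma$. Dominated convergence gives $v(\sigma')\to v(\sigma)$, and we can choose $\sigma_{k+1}$ with $v(\sigma_{k+1})=\theta$.

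If another real value gave the same volume fraction, then by \eqref{gap} the set $E_{k+1}$ would almost surely be empty or have full measure. The second alternative is impossible, as its pieces are bounded and separated. The first contradicts $\theta>0$.
\end{proof}

We call $E^h(t):=E_{\lfloor t/h\rfloor}$ the \emph{discrete volume preserving flow}, and set $\La^h(t):=\La_{\lfloor t/h\rfloor}$. Each $E_{k+1}$ is the union of the solutions of \eqref{inc} for the pieces of $E_k$. It therefore minimizes $P(F)+h^{-1}\int_Fd_{E_k}$ among compactly supported perturbations that preserve volume. This is the scheme of \cite{MPS} in infinite volume, and $\La^h$ is the time integral of its multiplier.

A \emph{flat flow} is a family of random sets $(E(t))_{t\ge0}$ whose finite dimensional distributions, in the $L^1_{loc}$ topology, are limits of those of $(E^h(t))_{t\geq0}$ along a sequence $h\to0$. We identify $E(t)$ with its points of density one. Flat flows are stationary in space and have volume fraction $\theta$.

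\begin{proposition}\label{flat}
Every sequence of time steps tending to zero has a subsequence that defines a flat flow.
\end{proposition}

\begin{proof}
Let $e_k$ be the expected perimeter of $E_k$ per unit volume, so that $e_0\le C\theta$. Let $\mathcal D_k$ be the expected integral of $|d_{E_{k-1}}|$ over $E_k\Delta E_{k-1}$ per unit volume. For each $(k-1)$-cluster $S$, use $E^S_{k-1}$ as a competitor in \eqref{inc}. The clusters are finite and the construction commutes with translations, so by the mass transport principle these inequalities can be summed per unit volume. The terms containing $\sigma_k$ cancel, and
\[
e_k+\mathcal D_k/h\le e_{k-1}.
\]
By Lemma \ref{onestep}-ii), $|d_{E_{k-1}}-\sigma_k|\le\beta\sqrt h$ on $\partial E_k$. The usual density estimate \cite{LS,Mag} then gives $P(E_k;B_s(x))\ge cs^n$ for $x\in\partial E_k$ and $s\le\sqrt h$. Thus $\Pr(\dist(0,\partial E_k)\le s)\le Cs\theta$, a bound which is immediate for $k=0$. Consequently
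\[
\Pr(0\in E_k\Delta E_{k-1})\le\mathcal D_k/s+Cs\theta .
\]
Summing with $s=h/\sqrt{t_k-t_j}$, we get $\Pr(0\in E_k\Delta E_j)\le C\theta\sqrt{t_k-t_j}$ for $j<k$. The perimeter bound gives tightness in $L^1_{loc}$. A diagonal argument over rational times, together with this modulus of continuity, concludes the proof.
\end{proof}

\subsection{Long-time behaviour}
For a discrete or flat flow, let
\[
\Gamma_t(x):=\Pr\big(0\in E(t),\ x\in E(t)\big)-\theta^2
\]
be the correlation function, and let $e(t)$ be the expected perimeter per unit volume. We can now state our main result.

\begin{theorem}\label{main}
For every $N\ge2$ there are $\theta_0>0$ and $C>1$ with the following property. Let $0<\theta\le\theta_0$, let $\mu$ be any probability measure on $[1,2]$ with a density, and put $K:=\theta^{-C}$. Let $E(t)$ be the discrete volume preserving flow with any step $h\in(0,1]$, or any flat flow. Then for every $t\ge1$:
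\begin{itemize}
\item[i)] $\Pr\big(E(t)\cap B_{\sqrt t/K}\ne\emptyset\big)\le C\theta\log(1/\theta)$;
\item[ii)] for $R\ge K\sqrt t$, the set $E(t)\cap B_R$ contains a ball of radius $\sqrt t$ with probability at least $1-\exp\big(-(R/(K\sqrt t))^N\big)$;
\item[iii)] $0\le\Gamma_t(x)\le\theta\,(K\sqrt t/|x|)^{2N}$, and
\[
K^{-1}t^{N/2}\le\int_{\R^N}\Gamma_t(x)\,dx\le Kt^{N/2};
\]
\item[iv)] $e(t)\ge1/(K\sqrt t)$.
\end{itemize}
The discrete flows also satisfy:
\begin{itemize}
\item[v)] the probability that the origin lies in a connected component of $E^h(t)$ of diameter at least $R$ is at most $\theta(K\sqrt t/R)^{2N}$;
\item[vi)] $\sqrt t/C-2\le\La^h(t)\le K\sqrt t$.
\end{itemize}
\end{theorem}

We already know that $\ell_k$ and $L_k$ are comparable, and that $L_k\ge\sqrt{t_k}$. It remains to show that $\ell_k$ cannot be much larger than $\sqrt{t_k}$. That could only happen through a sudden drop of $\La$, which the next lemma excludes.

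\begin{lemma}\label{drop}
At every balanced time, $\ell_k\le\theta^{-1}(1+\sqrt{t_k})$.
\end{lemma}

\begin{proof}
Suppose not. Write $\ell:=\ell_k$, and take $i^*<j^*$ as in Lemma \ref{barriers}-iii). Then $\ell_{j^*}=\ell$ and $j^*$ is balanced, so we may assume that $k=j^*$. Since $t_k\le\theta^2\ell^2$,
\[
\La_k-\La_{i^*}\le-\ell/2 .
\]
Let $(S,k)$ be a round $R$-witness with $\ell/2<R\le Y_0L_k\le C\ell$. We claim that there is $s$ such that
\begin{equation}\label{shrink}
B_s(x)\subset E^S_{i^*}\qquad\text{and}\qquad E^S_k\subset B_{s-\ell/4}(x).
\end{equation}
We distinguish three cases, in the notation of Definition \ref{round}.

If $i^*\le j_1$, take $s=\rho_{i^*}-\eta R$. The second inclusion follows from \eqref{outer}, since $\rho_k\le\rho_{i^*}-\ell/2$.

Suppose that $i^*>j_1$ and $\rho_i\ge4\eta R$ for all $i\in[j_1,i^*]$. We apply Lemma \ref{barriers}-ii) from time $j_1$ with $w=\eta R$, noting that $w\ge\beta$ and $2nt_k/w\le w$. It gives the first inclusion with $s=\rho_{i^*}-2\eta R$, and the second follows again from \eqref{outer}.

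In the remaining case, \eqref{outer} gives $E^S_i\subset B_{5\eta R}(x)$ for some $i\le i^*$. Let $s':=\sup\{|y-x|:y\in E^S_{i^*}\}$. By Lemma \ref{barriers}-iv) and i), we can take $s=s'-10\eta R$.

This proves \eqref{shrink}. Since $s\le D(S,k)\le C\ell$, it follows that
\begin{equation}\label{loss}
D(S,k)\le C\ell\qquad\text{and}\qquad|E^S_k|\le(1-c)|E^S_{i^*}| .
\end{equation}
Let $F$ be the union of the sets $E^S_k$ over all $k$-clusters satisfying \eqref{loss}. By \eqref{typ}, $\Pr(0\in F)\ge\theta-C\theta^{3/2}$. On the other hand, distinct $k$-clusters have disjoint sets at time $i^*$, so for every $X>0$
\[
|F\cap B_X|\le(1-c)\,|E_{i^*}\cap B_{X+C\ell}| .
\]
Taking expectations and letting $X\to\infty$, we get $\theta-C\theta^{3/2}\le(1-c)\theta$. This is false for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first treat the discrete flow. Let $k=\lfloor t/h\rfloor$, so that $t/2\le t_k\le t$. By \eqref{basic}, \eqref{H} and Lemma \ref{drop},
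\begin{equation}\label{scales}
\theta^{C}\sqrt t\le\ell_k\le L_k\le\theta^{-C}\sqrt t,\qquad L_k\ge\sqrt{t/2}.
\end{equation}

\smallskip\noindent{\bf Step 1.} (Voids and droplets) Item i) follows from \eqref{void} and \eqref{scales}. Item v) follows from \eqref{tail}, since $q\ge2N$ and each connected component of $E_k$ belongs to a single cluster.

By Lemma \ref{seeds} and the Harris--FKG inequality, with probability at least $\theta^C$ the particles in $B_{CL_k}$ produce $B_{\sqrt t}$ at time $k$. For $R\ge K\sqrt t$, the ball $B_R$ contains at least $(cR/L_k)^N$ disjoint translates of $B_{CL_k}$. The corresponding events are independent, and ii) follows.

\smallskip\noindent{\bf Step 2.} (Correlations and perimeter) The Harris--FKG inequality gives $\Gamma_t\ge0$, and clearly $\Gamma_t\le\theta$. Let $R=|x|/2\ge L_k$. If $0\in E_k$ and the corresponding cluster has $D<R$, then the particles centred in $B_R$ already cover $0$ at time $k$. The latter event has probability at most $\theta$, and is independent of its translate by $x$. Hence $\Gamma_t(x)$ is at most twice the probability in \eqref{tail}, and for all $x$
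\begin{equation}\label{cov}
\Gamma_t(x)\le\theta\min\{1,(CL_k/|x|)^{2N}\}.
\end{equation}
This gives the upper bounds in iii).

For the lower bound let $Z:=|E_k\cap B_{L_k/2}|/|B_{L_k/2}|$. Then $\Ex Z=\theta$, and $\Pr(Z=1)\ge\theta^{2\nu}$ by Lemma \ref{seeds}. Therefore
\[
(1-\theta)^2\theta^{2\nu}\le\operatorname{Var}Z\le\frac1{|B_{L_k/2}|}\int_{\R^N}\Gamma_t\,dx .
\]
Finally, the translation estimate for sets of finite perimeter gives
\[
\theta(1-\theta)-\Gamma_t(x)=\Pr(0\in E_k,\ x\notin E_k)\le|x|\,e(t).
\]
Choosing $|x|$ a large multiple of $L_k$ and using \eqref{cov}, we obtain iv).

\smallskip\noindent{\bf Step 3.} (The multiplier) The upper bound in vi) holds because $\La_k\le L_k$. If $k$ is not balanced, then $\La_k\ge L_k/2$ by \eqref{basic}. If $k$ is balanced, then on the event \eqref{typ} the set $E_k\cap B_{\ell_k/2}$ lies in a ball of radius $\La_k+2+C\eta\ell_k$, by \eqref{outer}. By \eqref{void}, it is nonempty with probability at most $C\theta$. Computing its expected volume, we find
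\[
\theta\le C\theta^{3/2}+C\theta\,\Big(\frac{\max\{\La_k+2+C\eta\ell_k,0\}}{\ell_k}\Big)^N .
\]
Thus $\La_k\ge c\ell_k-2\ge cL_k/(2A)-2$, and vi) follows from \eqref{scales}.

\smallskip\noindent{\bf Step 4.} (Flat flows) Up to null sets, the events that $E$ misses a given ball, and that $E\cap B_R$ contains a ball of a given radius, are closed in $L^1_{loc}$. Lower bounds on their probabilities pass to the limit $h\to0$, which gives i) and ii). The functions $\Gamma_t$ are uniformly Lipschitz, because $e_k\le C\theta$, and so they converge locally uniformly. By \eqref{cov} and \eqref{scales}, their integrals converge as well. This gives iii), and iv) follows from iii) as in Step 2, after enlarging $C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Aizenman, J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A 21 (1988).

\bibitem{ATW} F. Almgren, J. E. Taylor, L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).

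\bibitem{AJJ} V. Arya, S. Jeon, V. Julin, \emph{Eventual regularity of the volume-preserving mean curvature flow in three and two dimensions}, arXiv:2603.24091.

\bibitem{vdB} J. van den Berg, \emph{A note on disjoint-occurrence inequalities for marked Poisson point processes}, J. Appl. Probab. 33 (1996).

\bibitem{BS} F. Brock, A. Yu. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem{Ch} A. Chambolle, \emph{An algorithm for mean curvature motion}, Interfaces Free Bound. 6 (2004).

\bibitem{CG} B. Chow, R. Gulliver, \emph{Aleksandrov reflection and nonlinear evolution equations, I}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem{Con} J. G. Conlon, \emph{Bounds on coarsening rates for the Lifschitz--Slyozov--Wagner equation}, arXiv:0911.4935.

\bibitem{CMPS} M. Conti, B. Meerson, A. Peleg, P. V. Sasorov, \emph{Phase ordering with a global conservation law: Ostwald ripening and coalescence}, Phys. Rev. E 65 (2002).

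\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin, H. Kesten, \emph{Greedy lattice animals I: upper bounds}, Ann. Appl. Probab. 3 (1993).

\bibitem{Dai} S. Dai, \emph{On the shortening rate of collections of plane convex curves by the area-preserving mean curvature flow}, SIAM J. Math. Anal. 42 (2010).

\bibitem{FK} W. M. Feldman, I. C. Kim, \emph{Dynamic stability of equilibrium capillary drops}, Arch. Ration. Mech. Anal. 211 (2014).

\bibitem{FSS} L. R. Fontes, R. H. Schonmann, V. Sidoravicius, \emph{Stretched exponential fixation in stochastic Ising models at zero temperature}, Comm. Math. Phys. 228 (2002).

\bibitem{Gou} J.-B. Gou\'er\'e, \emph{Subcritical regimes in the Poisson Boolean model of continuum percolation}, Ann. Probab. 36 (2008).

\bibitem{JMOS} V. Julin, M. Morini, F. Oronzio, E. Spadaro, \emph{A sharp quantitative Alexandrov inequality and applications to volume preserving geometric flows in 3D}, Arch. Ration. Mech. Anal. (2025).

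\bibitem{JMPS} V. Julin, M. Morini, M. Ponsiglione, E. Spadaro, \emph{The asymptotics of the area-preserving mean curvature and the Mullins--Sekerka flow in two dimensions}, Math. Ann. 387 (2023).

\bibitem{JN} V. Julin, J. Niinikoski, \emph{Quantitative Alexandrov theorem and asymptotic behavior of the volume preserving mean curvature flow}, Anal. PDE 16 (2023).

\bibitem{KO} R. V. Kohn, F. Otto, \emph{Upper bounds on coarsening rates}, Comm. Math. Phys. 229 (2002).

\bibitem{KL} D. Kwon, H. Liu, \emph{Symmetry, separation, and stability for the volume-preserving mean curvature flow}, arXiv:2612.25398.

\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.

\bibitem{LiSl} I. M. Lifshitz, V. V. Slyozov, \emph{The kinetics of precipitation from supersaturated solid solutions}, J. Phys. Chem. Solids 19 (1961).

\bibitem{LS} S. Luckhaus, T. Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995).

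\bibitem{Mag} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{MPS} M. Morini, M. Ponsiglione, E. Spadaro, \emph{Long time behaviour of discrete volume preserving mean curvature flows}, J. Reine Angew. Math. 784 (2022); arXiv:2004.04799.

\bibitem{MuSe} L. Mugnai, C. Seis, \emph{On the coarsening rates for attachment-limited kinetics}, SIAM J. Math. Anal. 45 (2013).

\bibitem{MSS} L. Mugnai, C. Seis, E. Spadaro, \emph{Global solutions to the volume-preserving mean-curvature flow}, Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{W} C. Wagner, \emph{Theorie der Alterung von Niederschl\"agen durch Uml\"osen (Ostwald-Reifung)}, Z. Elektrochem. 65 (1961).

\end{thebibliography}

\end{document}
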